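\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\sph{\mathbb{S}^{d-1}}
\def\a{{\alpha}}
\def\l{{\lambda}}
\def\o{{\omega}}
\def\la{{\langle}}
\def\ra{{\rangle}}
\def\p{\partial}
\def\CB{{\mathcal B}}
\def\CT{{\mathcal T}}
\def\CW{{\mathcal W}}
\def\BB{{\mathbb B}}
\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Sharp estimates of mixed derivatives]
{Sharp Estimates of Mixed Derivatives and Moduli of Smoothness on the Sphere, the Ball and the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how well the pure derivatives of order $r\ge2$ of a spherical or
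trigonometric polynomial of degree $n$ control all its derivatives of order $r$.
In $L^1$ the best constant has the exact order $\log n/\log\log n$ if $r$ is even
and $(\log n)^{1-1/r}$ if $r$ is odd. This is the sharp form of Ornstein's
non-inequality for mixed derivatives. It leads to the exact relation between
the moduli of smoothness of Dai--Xu and of Ditzian, for every order and every
$1\le p\le\infty$. The upper bound $\log n/\log\log n$ holds for all
$\CC$-elliptic operators, and it is also the exact order in Korn's inequality in $L^1$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{DaX,DaX2}, Dai and Xu built a theory of approximation on the unit sphere
$\sph$ and the unit ball $\BB^d$ on the rotations of the coordinate planes.
Their modulus of smoothness $\o_r(f,t)_p$ takes $r$th differences in one plane at
a time, and their Sobolev space $\CW_p^r$ involves only the pure powers
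$D_{i,j}^r$ of the angular derivatives. The modulus $\wt\o_r(f,t)_p$ of
Ditzian \cite{Di}, by contrast, uses all rotations, and so it detects mixed
derivatives as well. It is a basic question how much is lost by leaving these out.
Dai and Xu showed that nothing is lost if $r\le2$ and $1<p<\infty$. Their results
do not decide the case $r\ge3$ or the endpoints $p=1,\infty$.

The present paper answers the question in all cases. For $r\ge2$ put
\begin{equation}\label{Lambda}
\Lambda_{r,p}(n):=\begin{cases}
1, & 1<p<\infty,\\
\log n, & p=\infty,\\
\log n/\log\log n, & p=1,\ r \text{ even},\\
(\log n)^{1-1/r}, & p=1,\ r \text{ odd}.
\end{cases}
\end{equation}
We prove that, for $d\ge3$,
$$
 \sup_{f}\frac{\wt\o_r(f,n^{-1})_p}{\o_r(f,n^{-1})_p}\sim\Lambda_{r,p}(n),
$$
and that $\Lambda_{r,p}(n)$ is also the order of the best constant with which
the $D_{i,j}^rf$ control all derivatives of order $r$ of a polynomial $f$ of degree $n$.

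The first two lines of \eqref{Lambda} need only classical tools. The substance of
the paper is the case $p=1$, which to our knowledge was open even on the
two-dimensional torus. Ornstein \cite{Or} proved that $\|\p_1\p_2u\|_1$ is not
bounded by a multiple of $\|\p_1^2u\|_1+\|\p_2^2u\|_1$. For trigonometric
polynomials of degree $n$, Kazaniecki and Wojciechowski \cite{KW} placed the best
constant between $(\log n)^{1/2}$ and $\log n$ and left its order open. We show that
it is $\log n/\log\log n$. In particular, the logarithmic bound
supplied by the theory of singular integrals is not sharp. We prove the improved
upper bound for every $\CC$-elliptic operator, and obtain in this way the sharp form
of Korn's inequality in $L^1$ and the sharp modulus of continuity of
functions of bounded deformation. We also find the exact order for each
individual mixed derivative, apart from the family $\p_i^{2l}\p_j^{2l}$, where a
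factor $\log\log n$ separates our bounds. This exception does not affect \eqref{Lambda}.

Section 2 collects earlier results and describes the origin of the methods. The
upper estimates are proved on $\RR^m$ in Section 3, and they are shown to be sharp
on the torus in Section 4. Section 5 contains the results on the sphere and the ball.

We write $A\lesssim B$ if $A\le cB$ with a constant $c$ that may depend on the
dimension, on $r$ and $p$ and on the differential operators involved, but not on
$n$ or on the function. The notation $A\sim B$ means $A\lesssim B\lesssim A$.
The Euclidean norm is $|\cdot|$, and $\nabla^ru$ is the array of all partial
derivatives of order $r$. The functions in our theorems are real, and
$n\ge16$ wherever a logarithm of $n$ appears.

\section{Pure and mixed derivatives: Earlier Work}

\subsection{Polynomials and angular derivatives on $\sph$}
The facts in this subsection can be found in \cite[Sections 2 and 3]{DaX2}. As there,
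$L^\infty(\sph)$ stands for $C(\sph)$. Let $\Pi_n$ consist of the restrictions to
$\sph$ of polynomials of degree at most $n$, and let $E_n(f)_p$ be the distance from $f$ to
$\Pi_{n-1}$ in $L^p(\sph)$. The operator $D_{i,j}=x_j\p_i-x_i\p_j$ generates the
rotations $Q_{i,j,\theta}$ of the $(x_i,x_j)$-plane. It preserves $\Pi_n$, and the
trigonometric Bernstein inequality gives
\begin{equation}\label{Bernstein}
 \|D_{i,j}f\|_p\le n\|f\|_p,\qquad f\in\Pi_n .
\end{equation}
There are linear operators $V_n:L^p(\sph)\to\Pi_{2n}$, bounded uniformly in $n$,
that reproduce $\Pi_n$, preserve the mean value and commute with every $D_{i,j}$. In
particular, $\|f-V_nf\|_p\lesssim E_n(f)_p$.

We shall compare the two quantities
$$
 [f]_{r,p}:=\sum_{i<j}\|D_{i,j}^rf\|_p,\qquad
 \|f\|_{r,p}:=\|f\|_p+\sum_{l=1}^r\ \sum_{i_1<j_1,\dots,i_l<j_l}
 \|D_{i_1,j_1}\cdots D_{i_l,j_l}f\|_p .
$$
The space $\CW_p^r$ has the norm $\|f\|_p+[f]_{r,p}$. Since the $D_{i,j}$ span every
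tangent space, $\|f\|_{r,p}$ is equivalent to the Sobolev norm defined by local charts.
For $1<p<\infty$ it is therefore equivalent to the norm
$\|f\|_p+\|(-\Delta_0)^{r/2}f\|_p$ of the classical space $W_p^r$, where $\Delta_0$ is
the Laplace--Beltrami operator (see \cite{Se}). For these $p$,
\cite[Proposition 3.3]{DaX2} states that $W_p^r\subset\CW_p^r$, with equality for $r=1,2$.

\subsection{Two moduli of smoothness}
For $Q\in SO(d)$ let $T_Qf(x)=f(Qx)$, and let $O_t$ be the set of rotations that move
no point of $\sph$ by a geodesic distance greater than $t$. The moduli of
\cite{DaX} and \cite{Di} are, respectively,
$$
 \o_r(f,t)_p=\max_{i<j}\sup_{|\theta|\le t}\|(I-T_{Q_{i,j,\theta}})^rf\|_p,\qquad
 \wt\o_r(f,t)_p=\sup_{Q\in O_t}\|(I-T_Q)^rf\|_p .
$$
Clearly $\o_r\le\wt\o_r$. We need the following result, \cite[Theorems 3.4 and 3.6]{DaX}.

\begin{thm}\label{thm:DX}
For $r\in\NN$, $1\le p\le\infty$ and $f\in L^p(\sph)$,
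$$
 E_n(f)_p\lesssim\o_r(f,n^{-1})_p\sim
 \inf_{g\in C^r(\sph)}\big\{\|f-g\|_p+n^{-r}[g]_{r,p}\big\}.
$$
\end{thm}

\subsection{Mixed derivatives in $L^1$ and $L^\infty$}
On $\RR^m$ the pure derivatives control the mixed ones in $L^p$, $1<p<\infty$, by
Mikhlin's multiplier theorem. They do not do so in $L^\infty$ \cite{LM} or in $L^1$
\cite{Or}. Conti, Faraco and Maggi \cite{CFM} gave short counterexamples in $L^1$
by means of laminates, and Kirchheim and Kristensen \cite{KK} derived Ornstein's
general theorem from a convexity principle. The dependence on the degree was
studied in \cite{KW}, where lower bounds $(\log n)^\theta$ with $\theta<1$ were
obtained from Riesz products and an inequality of Lata\l a \cite{La}.

Our lower bounds use Riesz products in the same way. The bound of power type in
Theorem \ref{thm:mixed} is essentially the construction of \cite{KW}. The bound
$\log n/\log\log n$ combines it with an alternation between two directions,
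as in laminates.

The upper bounds are the main new point. They start from the observation that the
$L^1$ norm of a smoothed vector field can stay almost constant from one scale to
the next only if the field has locally an almost constant direction. This
observation has been used to prove embedding theorems by Ayoush, Stolyarov and
Wojciechowski \cite{ASW} and by Stolyarov \cite{St}, and its qualitative form is
familiar from blow-up arguments for measures, as in \cite{DR}. We combine it with
estimates that express the rigidity of $u$ when the vector of its pure
derivatives has a constant direction.

\section{Upper estimates of mixed derivatives on $\RR^m$}

Let $m\ge2$. We denote by $M_h$ the Fourier multiplier operator with symbol $h$. The Poisson
semigroup $P_t$ has the symbol $e^{-t|\xi|}$ and the kernel
$\mathsf p_t(x)=c_mt(t^2+|x|^2)^{-(m+1)/2}$. We fix a real, even, smooth function
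$\phi$ that equals $1$ for $|\xi|\le1/2$ and $0$ for $|\xi|\ge1$, and let $S_t$ have
the symbol $\phi(t\xi)$.

Let $\CB_n$ be the class of real, scalar or vector valued, Schwartz functions
with spectrum in $\{1\le|\xi|\le n\}$. The estimates that we prove for $\CB_n$
are invariant under dilation, so they hold for every annulus whose radii have ratio $n$.

By an operator of order $r\ge1$ we mean $A=\sum_{|\a|=r}A_\a\p^\a$, where the $A_\a$
are constant real $N_2\times N_1$ matrices. We write $A(\zeta)=\sum A_\a\zeta^\a$. The
following condition is classical; see \cite{Sm}.

\begin{defn}
The operator $A$ is $\CC$-elliptic if $A(\zeta)$ is injective on $\CC^{N_1}$ for
every $\zeta\in\CC^m\setminus\{0\}$.
\end{defn}

Our main example is $Au=(\p_1^ru,\dots,\p_m^ru)$.

\subsection{Two lemmas on the Poisson semigroup}
The first lemma is standard.

\begin{lem}\label{lem:mult}
Let $h$ be smooth on $\RR^m\setminus\{0\}$ and positively homogeneous of degree $\sigma$.

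{\rm(i)} If $\sigma<0$ and $f$ has spectrum in $\{|\xi|\ge\rho\}$, or if $\sigma>0$
and $f$ has spectrum in $\{|\xi|\le\rho\}$, then $\|M_hf\|_1\le c\rho^\sigma\|f\|_1$.
The same is true on the torus.

{\rm(ii)} If $\sigma=0$ and $f\in\CB_n$, then
$|t\p_tP_tM_hf|\le c\,P_{t/2}|P_{t/2}f|$ pointwise.

The constants depend only on $m$, $\sigma$ and the $C^{m+2}$ norm of $h$ on the unit sphere.
\end{lem}

\begin{proof}
Split $h$ by a smooth dyadic partition of unity. The piece supported in
$|\xi|\sim2^j$ has a kernel bounded by $c2^{j(m+\sigma)}(1+2^j|x|)^{-m-2}$. Summing the
$L^1$ norms of the relevant kernels gives (i). In (ii) we may take $t=1$. The
pieces of $h(\xi)|\xi|e^{-|\xi|/2}$ satisfy the same bound with $\sigma=1$, with an
additional factor that decays faster than every power of $2^{-j}$ as $j\to\infty$.
The sum of these bounds is at most $c(1+|x|)^{-m-1}\lesssim\mathsf p_{1/2}(x)$.
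\end{proof}

If $A$ is $\CC$-elliptic, then $A(\xi)$ has the left inverse
$(A(\xi)^TA(\xi))^{-1}A(\xi)^T$ for real $\xi\ne0$. Hence (i) shows that
\begin{equation}\label{lower-order}
 \|\nabla^lu\|_1\lesssim\rho^{l-r}\|Au\|_1,\qquad 0\le l<r,
\end{equation}
if $u$ has spectrum in $\{|\xi|\ge\rho\}$.

For a real vector valued Schwartz function $F$ and $0<s<t$, define
$$
 e_F(t):=\|P_tF\|_1,\qquad
 \delta_F(x;s,t):=P_{t-s}|P_sF|(x)-|P_tF(x)|\ge0 .
$$
Then $0\le e_F(t)\le\|F\|_1$ and
\begin{equation}\label{defect}
 \int_{\RR^m}\delta_F(x;s,t)\,dx=e_F(s)-e_F(t).
\end{equation}
The quantity $\delta_F$ measures how far $P_sF$ is from having a constant direction near $x$.

\begin{lem}\label{lem:flat}
Fix $x,s,t$, and put $z=P_tF(x)$ and $\delta=\delta_F(x;s,t)$. If $\ell$ is a linear map
of norm at most $1$ with $\ell(z)=0$, then
$$
 P_{t-s}|\ell(P_sF)|(x)\le\sqrt{2\delta(|z|+\delta)} .
$$
\end{lem}

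\begin{proof}
Let $a=z/|z|$, or $a=0$ if $z=0$. For every vector $y$,
$$
 |\ell(y)|^2\le|y|^2-\la a,y\ra^2\le2|y|\,(|y|-\la a,y\ra).
$$
Take $y=P_sF(x')$ and integrate against $\mathsf p_{t-s}(x-x')\,dx'$. The integrals of $|y|$
and of $|y|-\la a,y\ra$ are $|z|+\delta$ and $\delta$, so the Cauchy--Schwarz inequality
gives the result.
\end{proof}

\subsection{$\CC$-elliptic operators}
For a unit vector $a$, let $\pi_a$ be the orthogonal projection onto $a^\perp$. The
next lemma shows that an $L^1$ estimate does hold when all components of $Av$ but
one are smooth.

\begin{lem}\label{lem:local}
Let $A$ be $\CC$-elliptic of order $r$. There are $s\in\NN$ and $R>0$ such that, for
all unit vectors $a\in\RR^{N_2}$, all smooth $v:\RR^m\to\RR^{N_1}$ and all $x\in\RR^m$,
\begin{equation}\label{local}
 \int_{B(x,1)}|\nabla^rv|\lesssim\int_{B(x,R)}
 \Big(|Av|+|\nabla^{r-1}v|+\sum_{l=0}^s|\nabla^l\pi_aAv|\Big),
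\end{equation}
with a constant independent of $a$.
\end{lem}

\begin{proof}
By compactness, it suffices to consider $a$ in a small neighborhood of a given $a_0$.
All bounds below are uniform in this neighborhood.

{\it Step 1. The characteristic directions.} The tensors $b\otimes\zeta^{\otimes r}$,
with $b\in\CC^{N_1}$ and $\zeta\in\CC^m$, form a closed algebraic cone, the cone over a
Segre--Veronese variety. The vector $A(\zeta)b$ is a linear function of this tensor. Hence
$$
 X=\{b\otimes\zeta^{\otimes r}:\ A(\zeta)b=a_0\}
$$
is a complex affine algebraic set. It is bounded, because
$|A(\zeta)b|\gtrsim|\zeta|^r|b|$ by $\CC$-ellipticity. A bounded complex affine
algebraic set is finite. If $\zeta\ne0$ and $\pi_{a_0}A(\zeta)$ is not injective, then
$A(\zeta)b=a_0$ for some $b$. Such $\zeta$ therefore lie on finitely many complex lines.
After a rotation of $\RR^m$ we may assume that $\zeta_1\ne0$ for all of them.

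{\it Step 2. Elimination.} Let $\Delta_{a,\iota}(\zeta)$ be the minors of order $N_1$ of
$\pi_aA(\zeta)$. By Step 1, the forms $\zeta_1$ and $\Delta_{a_0,\iota}$ have no common
zero other than $0$. By the Nullstellensatz there is $l\ge1$ such that every form of
degree $l$ can be written as $\zeta_1g_0+\sum_\iota g_\iota\Delta_{a_0,\iota}$, with forms
$g_0,g_\iota$ of the appropriate degrees. This says that a linear map between finite
dimensional spaces is onto. The corresponding map for $a$ near $a_0$ is then onto as well,
with a bounded right inverse.

Let $\mathbf e(\zeta)$ be the column of all monomials of degree $l-1$. For
$2\le i\le m$ we obtain a bounded constant matrix $Y_i$ such that the entries of
$(\zeta_iI-\zeta_1Y_i)\mathbf e(\zeta)$ are combinations of the $\Delta_{a,\iota}$, with
forms having bounded coefficients as factors. Multiplying by the adjugate matrix and
taking the entry that corresponds to $\zeta_i^{l-1}$, we find that the same is true of
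$$
 \Psi_i(\zeta):=\zeta_i^{l-1}\det(\zeta_iI-\zeta_1Y_i)
 =\prod_{\nu=1}^s(\zeta_i-c_{i,\nu}\zeta_1).
$$
Here the $c_{i,\nu}$ are bounded complex numbers, being zero or eigenvalues of $Y_i$.
By Cramer's rule, $\Delta_{a,\iota}I$ is a left multiple of $\pi_aA(\zeta)$. Consequently,
\begin{equation}\label{elim}
 \Psi_i(\p)v=C_i(\p)\,\pi_aAv,
\end{equation}
where $C_i$ is a matrix of forms of degree $s-r$ with bounded coefficients.

{\it Step 3. Averaging.} Call an operator admissible if it is the convolution with a
complex measure of bounded total variation, supported in a fixed ball. Let $\theta$
be a smooth radial probability density supported in the unit disc of $\CC$. For $w$ in
a bounded subset of $\CC^m$, put $\p_w=\sum w_i\p_i$ and
$$
 \Theta_wf(x)=\int_{\CC}f\big(x+\operatorname{Re}(\bar zw)\big)\,\theta(z)\,dz ,
$$
where $dz$ is the area measure. The $\bar z$-derivative of
$f(x+\operatorname{Re}(\bar zw))$ is $\frac12(\p_wf)(x+\operatorname{Re}(\bar zw))$.
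Integration by parts shows that $\Theta_w\p_w$ is admissible, as is $\Theta_w$.
The function $(\pi z)^{-1}\int_{|z'|>|z|}\theta(z')\,dz'$ is integrable and supported in
the unit disc, and its $\bar z$-derivative is the Dirac mass at $0$ minus $\theta$. Hence
$I-\Theta_w=G_w\p_w$ with an admissible $G_w$.

Write $\Theta_{i,\nu}$ for $\Theta_w$ with $w=e_i-c_{i,\nu}e_1$. For each $i$,
$$
 I=\sum_{\nu=1}^s\Theta_{i,\nu}\prod_{\nu'<\nu}(I-\Theta_{i,\nu'})
   +\prod_{\nu=1}^s(I-\Theta_{i,\nu}).
$$
The last product is admissible, and it is also the composition of an admissible operator
with $\Psi_i(\p)$. Multiplying these identities for $i=2,\dots,m$, we get
\begin{equation}\label{partition}
 I=\sum_{\gamma}H_\gamma\Theta^\gamma+\sum_{i=2}^mH_i\Psi_i(\p)
\end{equation}
with admissible $H_\gamma$ and $H_i$. Here $\gamma$ runs over the vectors
$(1,c_{2,\nu_2},\dots,c_{m,\nu_m})$, and $\Theta^\gamma=\prod_i\Theta_{i,\nu_i}$.

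{\it Step 4. Conclusion.} For $|\a|=r$ we have
$\zeta^\a-\gamma^\a\zeta_1^r=\sum_{i\ge2}(\zeta_i-\gamma_i\zeta_1)b_i(\zeta)$, with forms $b_i$ of
degree $r-1$ and bounded coefficients. The operators $\Theta^\gamma(\p_i-\gamma_i\p_1)$ are
admissible. Thus, modulo admissible operators applied to the entries of $\nabla^{r-1}v$,
$$
 \Theta^\gamma\p^\a v\equiv\gamma^\a\,\Theta^\gamma\p_1^rv,\qquad\text{and hence}\qquad
 \Theta^\gamma Av\equiv A(\gamma)\,\Theta^\gamma\p_1^rv .
$$
Since $1\le|\gamma|\lesssim1$, the matrix $A(\gamma)$ has a bounded left inverse. So
$\Theta^\gamma\p^\a v$ is obtained from the entries of $Av$ and $\nabla^{r-1}v$ by admissible
operators. Applying \eqref{partition} to $\p^\a v$ and using \eqref{elim} for the second
sum, we arrive at \eqref{local}.
\end{proof}

\begin{thm}\label{thm:upper}
If $A$ is $\CC$-elliptic of order $r$, then
$$
 \|\nabla^ru\|_1\lesssim\frac{\log n}{\log\log n}\,\|Au\|_1,\qquad u\in\CB_n .
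$$
\end{thm}

\begin{proof}
Let $F=Au$, and let $s$ be as in Lemma \ref{lem:local}. We claim that, for all $L\ge2$ and $t>0$,
\begin{equation}\label{block}
 \|\nabla^r(S_{t/L}-S_t)u\|_1\lesssim\|F\|_1
   +L^{s+m}\|F\|_1^{1/2}\big(e_F(t/L)-e_F(t)\big)^{1/2}.
\end{equation}
We prove this for every Schwartz function $u$, so that by dilation we may take $t=1$.
Put $\tau=1/L$ and $v=(S_\tau-S_1)u$. The spectrum of $v$ lies in $\{|\xi|\ge1/2\}$, so
\eqref{lower-order} gives
\begin{equation}\label{easy}
 \|Av\|_1+\|\nabla^{r-1}v\|_1\lesssim\|F\|_1 .
\end{equation}

For $0<\sigma\le1$ let $K^\sigma$ be the function with Fourier transform
$$
 \phi(\xi)e^{\sigma|\xi|}=2\phi(\xi)\cosh(\sigma|\xi|)-\phi(\xi)e^{-\sigma|\xi|}.
$$
The first term on the right is bounded in the Schwartz class, and the second corresponds to
the convolution of a fixed Schwartz function with $\mathsf p_\sigma$. Hence
$|\nabla^lK^\sigma|\lesssim\mathsf p_1$ for $l\le s$, uniformly in $\sigma$. Now $Av=K*P_\tau F$
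with $K(x)=L^mK^1(Lx)-K^\tau(x)$, and $|\nabla^lK|\lesssim L^{s+m}\mathsf p_1$ for $l\le s$.
Moreover, $\mathsf p_1(y+y')\lesssim\mathsf p_{1-\tau}(y)$ for $|y'|\le R$. It follows that,
for every unit vector $a$,
$$
 \sum_{l=0}^s\int_{B(x,R)}|\nabla^l\pi_aAv|\lesssim L^{s+m}\,P_{1-\tau}|\pi_aP_\tau F|(x).
$$
Given $x$, choose $a$ so that $\pi_aP_1F(x)=0$. Lemmas \ref{lem:local} and \ref{lem:flat} then yield
$$
 \int_{B(x,1)}|\nabla^rv|\lesssim\int_{B(x,R)}\big(|Av|+|\nabla^{r-1}v|\big)
 +L^{s+m}\big(\delta_F(x;\tau,1)\,P_{1-\tau}|P_\tau F|(x)\big)^{1/2}.
$$
Integrating in $x$, and using \eqref{easy}, the Cauchy--Schwarz inequality and
\eqref{defect}, we obtain \eqref{block}.

Let $u\in\CB_n$, and let $k$ be the least integer with $L^k\ge2n$. Then $S_1u=0$ and
$S_{L^{-k}}u=u$. We add the inequalities \eqref{block} for $t=L^{-j}$, $0\le j<k$. The
increments of $e_F$ have sum at most $\|F\|_1$, so that
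$$
 \|\nabla^ru\|_1\lesssim\big(k+L^{s+m}\sqrt k\,\big)\|F\|_1 .
$$
Take $L=2(\log n)^{1/(4s+4m)}$. Then $k\lesssim\log n/\log\log n$ and
$L^{s+m}\sqrt k\lesssim(\log n)^{3/4}$, which proves the theorem.
\end{proof}

\subsection{Symbols that are functions of the pure powers}
In this subsection $u$ is scalar, $F=(F_1,\dots,F_m)$ with $F_i=\p_i^ru$, and
$y(\xi)=(\xi_1^r,\dots,\xi_m^r)$. We write vectors as $y=(y_1,y')$. If $r$ is odd, then $\xi^\a$
is a function of $y(\xi)$. We shall compare $P_t\p^\a u$ with the same nonlinear
function of $P_tF$, and this will save a power of $\log n$. We begin with smooth functions.

\begin{lem}\label{lem:smooth}
Let $g\in C^\infty(\RR^{m-1})$ be real and supported in the ball of radius $R\ge1$ about
the origin. Put $q(y)=y_1g(y'/y_1)$, with $q(y)=0$ if $y_1=0$. For $u\in\CB_n$ define
$G$ by $\wh G(\xi)=\mathrm i^r q(y(\xi))\wh u(\xi)$. Then
$$
 \|G\|_1\le c\min\Big\{\log n\,\|F_1\|_1,\ \big(\log n\,\|F_1\|_1\|F\|_1\big)^{1/2}\Big\},
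$$
where $c$ depends only on $m$, $r$, $R$ and the $C^{m+3}$ norm of $g$.
\end{lem}

\begin{proof}
Normalize so that $\|F_1\|_1=1$, and put $B=\|F\|_1\ge1$. By Lemma \ref{lem:mult},
$$
 \|G-P_tG\|_1\le t\|M_{|\xi|}G\|_1\lesssim tn\|G\|_1,\qquad
 \|P_tG\|_1\lesssim\|\p_tP_tG\|_1\lesssim t^{-1}\|G\|_1 .
$$
Hence there are $t_0\sim1/n$ and $t_1\sim1$ such that
\begin{equation}\label{ends}
 \|G\|_1\le2\|P_{t_0}G-P_{t_1}G\|_1 .
\end{equation}
The function $q(y)/y_1$ is smooth away from $0$ and homogeneous of degree $0$, and
$y(\xi)\ne0$ for $\xi\ne0$. So Lemma \ref{lem:mult}(ii) gives
$\|t\p_tP_tG\|_1\lesssim1$, and \eqref{ends} gives $\|G\|_1\lesssim\log n$. It remains to
prove $\|G\|_1\lesssim(B\log n)^{1/2}$ under the assumption $B\le\log n$.

Let $J=\lceil\log_2B\rceil$ and $\mathcal L=\{1,2^{-1},\dots,2^{-J}\}$. For $\l\in\mathcal L$ write
$y^\l=(y_1,\l y')$, and define
$$
 \delta(x,t)=\sum_{\l\in\mathcal L}\delta_{F^\l}(x;t/2,t),\qquad
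 W(x,t)=|P_tF_1(x)|+B^{-1}|P_tF(x)| .
$$
Then $\int W(x,t)\,dx\le2$. For a nonnegative nonincreasing function $e$ we have
$\int_0^\infty(e(t/2)-e(t))\,dt/t\le\sup e$. Therefore, by \eqref{defect},
\begin{equation}\label{total}
 \int_0^\infty\!\!\int_{\RR^m}\delta(x,t)\,dx\,\frac{dt}t
 \le\sum_{\l\in\mathcal L}\|F^\l\|_1\le\sum_{\l\in\mathcal L}(1+\l B)\lesssim B .
\end{equation}

Consider $Z_t(x)=P_tG(x)-q(P_tF(x))$. We claim that, for each $x$ and almost every $t$,
\begin{equation}\label{key}
 |t\p_tZ_t(x)|\lesssim\big(W(x,t)\,\delta(x,t)\big)^{1/2}+\delta(x,t).
\end{equation}
The function $q$ is Lipschitz, and smooth away from $0$. Thus $Z_t(x)$ is locally
Lipschitz in $t$, and the chain rule holds for almost every $t$ if we agree that
$\nabla q(0)=0$. Fix such a $t$, and put $z=P_tF(x)$ and $q_z(y)=q(y)-\la\nabla q(z),y\ra$. Then
$$
 t\p_tZ_t(x)=(t\p_tP_t)\big[G-\la\nabla q(z),F\ra\big](x),
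$$
where $z$ is now a constant vector. The function in brackets has the Fourier transform
$\mathrm i^rq_z(y(\xi))\wh u(\xi)$. Suppose that $q_z(y)=\la H(y),\ell(y)\ra$, where $\ell$ is
linear and $H$ is positively homogeneous of degree $0$, with bounded $C^{m+2}$ norm on the
unit sphere. Then Lemma \ref{lem:mult}(ii) gives
\begin{equation}\label{factor}
 |t\p_tZ_t(x)|\lesssim P_{t/2}|\ell(P_{t/2}F)|(x).
\end{equation}
We choose the factorization according to the direction of $z$.

{\it Case 1: $z\ne0$ and $|z'|\le2R|z_1|$.} Let $a=z/|z|$. Since $q(\sigma y)=\sigma q(y)$ for all
real $\sigma$, negative ones included, $q_z$ vanishes at both $a$ and $-a$. On the unit
sphere, $\pi_ay$ is a system of local coordinates near each of these two points, and it
has no other zero. Taylor's formula and a partition of unity give the required
factorization with $\ell=\pi_a$, uniformly in $a$. As $|z|\lesssim|z_1|\le W(x,t)$,
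\eqref{key} follows from \eqref{factor} and Lemma \ref{lem:flat}.

{\it Case 2: $z=0$ or $|z'|>2R|z_1|$.} Now $q_z=q$. Put
$$
 \ell(y)=y_1-z_1\frac{\la z',y'\ra}{|z'|^2},\qquad \sigma=\frac{|z_1|}{|z'|}<\frac1{2R},
$$
or $\ell(y)=y_1$ and $\sigma=0$ if $z=0$. Then $\ell(z)=0$, and $|\ell(y)|\ge|y_1|/2\gtrsim|y|$ on the
support of $q$. So \eqref{factor} holds, with $H=q/\ell$. Let $\l$ be the least element of
$\mathcal L$ with $\l\ge\sigma$. As a linear function of $y^\l$, $\ell(y)$ has norm at most
$\sqrt2$. Also $\l\le2\sigma+B^{-1}$, so that $|z^\l|\le3W(x,t)$. Lemma \ref{lem:flat},
applied to $F^\l$, again gives \eqref{key}.

Finally, $|q(y)|\lesssim|y_1|$, so that $\|q(P_tF)\|_1\lesssim1$. From \eqref{ends},
\eqref{key}, \eqref{total} and the Cauchy--Schwarz inequality,
$$
 \|G\|_1\lesssim1+\int_{t_0}^{t_1}\|t\p_tZ_t\|_1\frac{dt}t
 \lesssim1+(B\log n)^{1/2}+B\lesssim(B\log n)^{1/2}.
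$$
This is the required bound.
\end{proof}

We call a multi-index $\a$ mixed if it has at least two nonzero entries, and we denote its
least nonzero entry by $\kappa(\a)$. Thus $1\le\kappa(\a)\le|\a|/2$.

\begin{thm}\label{thm:odd}
Let $\a$ be mixed, $|\a|=r$ and $\kappa=\kappa(\a)$. Assume that $r$ is odd or that all entries
of $\a$ are even. Then, for $u\in\CB_n$,
$$
 \|\p^\a u\|_1\lesssim\sum_{i=1}^m\|\p_i^ru\|_1\times
 \begin{cases}(\log n)^{1-\kappa/r},&\kappa<r/2,\\
 (\log n)^{1/2}\log\log n,&\kappa=r/2.\end{cases}
$$
\end{thm}

\begin{proof}
Take smooth, even functions $\chi_1,\dots,\chi_m$ on $\RR^m\setminus\{0\}$, homogeneous of
degree $0$ and with sum $1$, such that $|y|\le2\sqrt m\,|y_l|$ on the support of $\chi_l$.
As the hypothesis is symmetric in the variables, it suffices to treat the symbol
$\xi^\a\chi_1(y(\xi))$. The set $\mathcal I=\{i\ge2:\a_i>0\}$ is not empty. By the assumption on $\a$,
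$$
 \xi^\a=y_1\prod_{i\in\mathcal I}g_i(y_i/y_1),\qquad y=y(\xi),\quad\xi_1\ne0,
$$
where $g_i(\sigma)=(\sigma^{1/r})^{\a_i}$, with the real root, if $r$ is odd, and
$g_i(\sigma)=|\sigma|^{\a_i/r}$ if $r$ is even. Choose $\psi\in C_c^\infty(\RR\setminus\{0\})$ with
$\sum_{j\in\ZZ}\psi(2^{jr}\sigma)=1$ for $\sigma\ne0$. Our symbol is the sum of
$$
 h_{\mathbf j}(\xi)=\xi^\a\chi_1(y)\prod_{i\in\mathcal I}\psi(2^{j_ir}y_i/y_1),\qquad
 \mathbf j=(j_i)_{i\in\mathcal I},
$$
and $h_{\mathbf j}=0$ unless all $j_i\ge-j_0$, for a constant $j_0$. Let $j=\max_{i\in\mathcal I}j_i$, and set
$j_i=0$ for $i\notin\mathcal I$. In the variables $\eta_i=2^{j_i}\xi_i$,
$$
 h_{\mathbf j}(\xi)=2^{-\sum_ij_i\a_i}\,q_{\mathbf j}(y(\eta)),
$$
where $q_{\mathbf j}$ is associated, as in Lemma \ref{lem:smooth}, with the function
$$
 (\sigma_2,\dots,\sigma_m)\mapsto\chi_1(1,2^{-j_2r}\sigma_2,\dots,2^{-j_mr}\sigma_m)
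 \prod_{i\in\mathcal I}g_i(\sigma_i)\psi(\sigma_i).
$$
The supports and the derivatives of these functions are bounded uniformly in $\mathbf j$.

Apply Lemma \ref{lem:smooth} to $u(2^{j_1}x_1,\dots,2^{j_m}x_m)$. Its spectrum lies in an
annulus whose radii have ratio at most $c2^jn$. Apart from a Jacobian common to all terms,
the substitution leaves $\|F_1\|_1$ unchanged and multiplies $\|F\|_1$ by at most $c2^{jr}$.
With $k=\log n$, we obtain
$$
 \|M_{h_{\mathbf j}}u\|_1\lesssim2^{-\sum_ij_i\a_i}
 \min\big\{k+|j|,\ (k+|j|)^{1/2}2^{jr/2}\big\}\,\|F\|_1 .
$$
The sum of $2^{-\sum_ij_i\a_i}$ over all $\mathbf j$ with a given maximum $j$ is at most
$c2^{-j\kappa}$. Hence
$$
 \sum_{\mathbf j}\|M_{h_{\mathbf j}}u\|_1\lesssim
 \Big(k^{1/2}\sum_{j\ge-j_0,\ 2^{jr}\le k}2^{j(r/2-\kappa)}
 +\sum_{2^{jr}>k}(k+j)2^{-j\kappa}\Big)\|F\|_1 .
$$
The bracket is $O(k^{1-\kappa/r})$ if $\kappa<r/2$, and $O(k^{1/2}\log k)$ if $\kappa=r/2$.
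\end{proof}

\section{Sharp estimates of mixed derivatives on $\TT^m$}

Let $\CT_n$ denote the real, scalar or vector valued, trigonometric polynomials of degree
at most $n$ in each variable. The torus $\TT^m$ carries the normalized measure.

Theorems \ref{thm:upper} and \ref{thm:odd} hold for $u\in\CT_n$ as well. Indeed, we may assume
that $u$ has mean zero. Let $\psi\ne0$ be a real Schwartz function with compact spectrum,
and put $u_\varepsilon(x)=\psi(\varepsilon x)u(x)$. For small $\varepsilon$ its spectrum lies in
$\{1/2\le|\xi|\le2\sqrt m\,n\}$, and
$\varepsilon^m\|Bu_\varepsilon\|_{L^1(\RR^m)}\to\|\psi\|_1\|Bu\|_{L^1(\TT^m)}$ for every operator $B$
of order $r$. We now turn to lower bounds.

\subsection{Riesz products}
Fix trigonometric polynomials $w\ge0$ and $w^*\ge\sqrt w$ of one variable, such that $w$
has mean $1$ and $w^*$ has mean at most $1/5$. For $w$ one can take a Fej\'er kernel of high
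order, and then $w^*$ exists by the Weierstrass theorem. Let $b$ be a bound for their degrees.

Let $\xi^0,\xi^1\in\ZZ^m\setminus\{0\}$, let $\theta^0,\theta^1\in\RR^m$ satisfy
$\la\theta^0,\xi^0\ra=\la\theta^1,\xi^1\ra=1$, and let $v^0,v^1\in\RR^{N_1}$. We extend these to
sequences $\xi^j,\theta^j,v^j$ of period $2$. For an integer $L\ge L_0$, put $R_0=1$ and
$$
 R_j(x)=\prod_{l=1}^jw\big(L^l\la\xi^l,x\ra\big),\qquad
 u_{k,L}=\sum_{j=1}^kv^j\,\p_{\theta^j}^{-r}(R_j-R_{j-1}).
$$
Here $\p_\theta^{-r}$ has the symbol $(\mathrm i\la\theta,\eta\ra)^{-r}$, and $L_0$ is a large
constant depending on the data. The spectrum of $R_{j-1}$ lies in
$\{|\eta|\le c_0L^{j-1}\}$, and
\begin{equation}\label{difference}
 R_j-R_{j-1}=\sum_{0<|l|\le b}\wh w(l)\,e^{\mathrm ilL^j\la\xi^j,x\ra}R_{j-1}.
\end{equation}
Thus $u_{k,L}$ is a well defined real trigonometric polynomial of degree at most $cL^k$.

\begin{lem}\label{lem:Riesz}
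Let $B$ be an operator of order $r$, and let $\beta=|B(\xi^0)v^0-B(\xi^1)v^1|$. Then, with $c$
independent of $k$ and $L$,
$$
 \tfrac12(k-1)\beta-ck/L\le\|Bu_{k,L}\|_1\le k\beta+c+ck/L .
$$
\end{lem}

\begin{proof}
We first show that, for arbitrary vectors $a_j$,
\begin{equation}\label{Latala}
 \tfrac12\sum_j|a_j|\le\Big\|\sum_ja_jR_j\Big\|_1\le\sum_j|a_j| .
\end{equation}
This is a simple case of the type of inequality proved in \cite{La}. As $L$ is large, the
mean of a product $\prod_lg_l(L^l\la\xi^l,x\ra)$ of polynomials $g_l$ of degree at most $b$ is
the product of their means. Hence $\int R_j=1$ and, using $\sqrt w\le w^*$,
$\int\sqrt{R_iR_j}\le5^{i-j}$ for $i<j$. Isolating the largest term of a sum of vectors $y_j$ shows that
$$
 \Big|\sum_jy_j\Big|\ge\sum_j|y_j|-2\sum_{i<j}\sqrt{|y_i||y_j|}.
$$
Take $y_j=a_jR_j$ and integrate. Since
$\sum_{i<j}(|a_i|+|a_j|)5^{i-j}\le\frac12\sum_j|a_j|$, we obtain \eqref{Latala}.

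Next, $Bu_{k,L}=\sum_jM_{h_j}(R_j-R_{j-1})$ with $h_j(\eta)=B(\eta)v^j/\la\theta^j,\eta\ra^r$. The function
$h_j$ is homogeneous of degree $0$, and it equals $\beta_j:=B(\xi^j)v^j$ at all nonzero multiples
of $\xi^j$. Let $\chi\in C_c^\infty(\RR^m)$ equal $1$ for $|\zeta|\le c_0$. On the $l$th term of
\eqref{difference}, the operator $M_{h_j}-\beta_j$ acts by multiplying the Fourier coefficient of
$R_{j-1}$ at $\eta$ by
$$
 \chi(\zeta)\big[h_j(l\xi^j+\zeta/L)-h_j(l\xi^j)\big],\qquad\zeta=\eta/L^{j-1}.
$$
This function of $\zeta$ has fixed compact support, and its $C^{m+1}$ norm is $O(1/L)$. Its
norm as a multiplier of $L^1$ is therefore $O(1/L)$. Consequently, $Bu_{k,L}$ differs by at most
$ck/L$ in $L^1$ from
$$
 \sum_{j=1}^k\beta_j(R_j-R_{j-1})=\beta_kR_k-\beta_1R_0+\sum_{j=1}^{k-1}(\beta_j-\beta_{j+1})R_j ,
$$
and \eqref{Latala} completes the proof.
\end{proof}

\subsection{The exact orders}
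The bound of Theorem \ref{thm:upper} is attained as soon as $A$ fails to distinguish two plane waves.

\begin{thm}\label{thm:sharp}
Let $A$ and $B$ be operators of order $r$, and let $A$ be $\CC$-elliptic. Suppose that
$$
 A(\xi^0)v^0=A(\xi^1)v^1\quad\text{and}\quad B(\xi^0)v^0\ne B(\xi^1)v^1
$$
for some $\xi^0,\xi^1\in\ZZ^m\setminus\{0\}$ and $v^0,v^1\in\RR^{N_1}$. Then, the supremum being taken
over nonconstant $u$,
$$
 \sup_{u\in\CT_n}\frac{\|Bu\|_1}{\|Au\|_1}\sim\frac{\log n}{\log\log n}.
$$
\end{thm}

\begin{proof}
The upper bound is Theorem \ref{thm:upper}. For the lower bound take $L=k$ in Lemma
\ref{lem:Riesz}. For large $k$ it gives $\|Au_{k,k}\|_1\lesssim1$ and $\|Bu_{k,k}\|_1\gtrsim k$. The
largest $k$ with $ck^k\le n$ satisfies $k\sim\log n/\log\log n$.
\end{proof}

\begin{thm}\label{thm:mixed}
Let $\a$ be mixed, $|\a|=r$ and $\kappa=\kappa(\a)$. Let $C_\a(n)$ be the least constant such that
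$$
 \|\p^\a u\|_1\le C_\a(n)\sum_{i=1}^m\|\p_i^ru\|_1,\qquad u\in\CT_n .
$$

{\rm(i)} If $r$ is even and $\a$ has an odd entry, then $C_\a(n)\sim\log n/\log\log n$.

{\rm(ii)} If {\rm(i)} does not apply and $\kappa<r/2$, then $C_\a(n)\sim(\log n)^{1-\kappa/r}$.

{\rm(iii)} In the remaining case, $\p^\a=\p_i^{2l}\p_j^{2l}$, we have
$$
 (\log n)^{1/2}\lesssim C_\a(n)\lesssim(\log n)^{1/2}\log\log n .
$$
In particular, $\max_{|\a|=r}C_\a(n)\sim C_{(r-1,1,0,\dots,0)}(n)\sim\Lambda_{r,1}(n)$ for every $r\ge2$.
\end{thm}

\begin{proof}
For (i), let $\a_i$ be odd and apply Theorem \ref{thm:sharp} with $v^0=v^1=1$,
$\xi^0=(1,\dots,1)$ and $\xi^1=\xi^0-2e_i$. The upper bounds in (ii) and (iii) are Theorem
\ref{thm:odd}.

It remains to prove $C_\a(n)\gtrsim(\log n)^{1-\kappa/r}$. We may assume that $\a_m=\kappa$. On $\TT^2$
take $u=u_{k,L}$ with $\xi^0=(1,0)$, $\xi^1=(1,1)$, $\theta^0=\theta^1=(1,0)$ and $v^0=v^1=1$. Then
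$\p_1^ru=R_k-1$, which has norm at most $2$. If $L$ is a sufficiently large constant and
$k\ge2$, Lemma \ref{lem:Riesz} gives $\|\p_2^ru\|_1\lesssim k$ and
$\|\p_1^{r-\kappa}\p_2^\kappa u\|_1\gtrsim k$. Let $J=\lceil k^{1/r}\rceil$ and
$$
 U(x)=J^{-r}u\big(J(x_1+\dots+x_{m-1}),\,x_m\big).
$$
Then $\|\p_i^rU\|_1\lesssim1$ for all $i$, while $\|\p^\a U\|_1\gtrsim kJ^{-\kappa}\sim k^{1-\kappa/r}$. The
degree of $U$ is at most $cJL^k$, which allows $k\sim\log n$.
\end{proof}

Theorem \ref{thm:sharp} also applies to the symmetric gradient
$\mathcal Eu=\frac12(\nabla u+\nabla u^T)$ of a vector field. Recall that
$u\in L^1(\RR^m;\RR^m)$ has bounded deformation if $\mathcal Eu$ is a finite measure, and that
$\|u\|_{BD}=\|u\|_1+|\mathcal Eu|(\RR^m)$.

\begin{cor}
The best constant in Korn's inequality $\|\nabla u\|_1\le C\|\mathcal Eu\|_1$ for $u\in\CT_n$ has the
order $\log n/\log\log n$. Moreover, on $\RR^m$,
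$$
 \sup_{\|u\|_{BD}\le1}\ \sup_{|h|\le1/n}\|u(\cdot+h)-u\|_1\sim\frac{\log n}{n\log\log n}.
$$
\end{cor}

\begin{proof}
If $\zeta v^T+v\zeta^T=0$ and $\zeta_i\ne0$, then $v_i=0$, and then $v=0$. So $\mathcal E$ is
$\CC$-elliptic, and Theorem \ref{thm:sharp} applies with $B=\nabla$, $\xi^0=v^1=e_1$ and
$\xi^1=v^0=e_2$.

For the upper bound in the second assertion we may assume, by truncation and mollification,
that $u\in C_c^\infty$. Write
\begin{equation}\label{three}
 u=S_{1/2}u+(S_{1/n}-S_{1/2})u+(u-S_{1/n}u).
\end{equation}
The gradient of the first term has norm at most $c\|u\|_1$. The second term belongs to $\CB_n$,
so Theorem \ref{thm:upper} applies to it. The third has norm at most $cn^{-1}\|\mathcal Eu\|_1$ by
\eqref{lower-order}. This proves the upper bound.

For the lower bound, take an extremal polynomial of degree $\lfloor\sqrt n\rfloor$ for Korn's
inequality, with mean zero and with symmetric gradient of norm $1$. Multiply it by a fixed
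smooth cutoff that equals $1$ on $[-\pi,\pi]^m$. By \eqref{lower-order} and Bernstein's
inequality, the product $u$ satisfies $\|u\|_{BD}\lesssim1$ and $\|\nabla^2u\|_1\lesssim n$. Also
$\|\p_iu\|_1\gtrsim\log n/\log\log n$ for some $i$. Taylor's formula with $h=e_i/n$ finishes the proof.
\end{proof}

\section{Sobolev spaces and moduli of smoothness on $\sph$ and $\BB^d$}

Let $r\ge2$, $d\ge3$ and $m=d-1$. The link with the preceding sections is the following. On
either of the hemispheres $\pm x_l>0$, use the $x_i$ with $i\ne l$ as coordinates. Then
$D_{i,l}=x_l\p_i$, so that
\begin{equation}\label{chart}
 D_{i,l}^r=x_l^r\,\p_i^r+\text{terms of order less than $r$ with smooth coefficients}.
\end{equation}
We first move the extremal functions to the sphere.

\begin{lem}\label{lem:example}
Let $p=1$ or $p=\infty$. For every large $n$ there are $g\in C^\infty(\sph)$ and
$s\in\{0,\dots,r\}$ such that, with $D=D_{1,d}+sD_{2,d}$,
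$$
 [g]_{r,p}\lesssim1,\qquad\|g\|_{r+1,p}\lesssim n,\qquad\|D^rg\|_p\gtrsim\Lambda_{r,p}(n).
$$
\end{lem}

\begin{proof}
Let $N=\lfloor n^{1/3}\rfloor$, so that $\Lambda_{r,p}(N)\sim\Lambda_{r,p}(n)$. There is
$v\in C^\infty(\RR^m)$, supported in a fixed ball, such that
\begin{equation}\label{model}
\begin{gathered}
 \sum_{l<r}\|\nabla^lv\|_p+\sum_{i=1}^m\|\p_i^rv\|_p\lesssim1,\qquad
 \|\nabla^rv\|_p+\|\nabla^{r+1}v\|_p\lesssim N^2,\\
 \|\p_1^{r-1}\p_2v\|_p\gtrsim\Lambda_{r,p}(N).
\end{gathered}
\end{equation}
To see this, let $\chi\in C_c^\infty(\RR^m)$ equal $1$ on $[-\pi,\pi]^m$. For $p=1$ take $v=\chi u$,
where $u\in\CT_N$ has mean zero, satisfies $\sum_i\|\p_i^ru\|_1=1$, and is extremal for
$\p_1^{r-1}\p_2$ in Theorem \ref{thm:mixed}. The upper bounds follow from \eqref{lower-order}
and Bernstein's inequality. For $p=\infty$ take the classical example
$$
 v(x)=x_1^{r-1}x_2\sum_{1\le2^j\le N}\chi(2^jx).
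$$
The derivatives of order $l$ of the $j$th term are $O(2^{j(l-r)})$, and its pure derivatives
of order $r$ vanish unless $|x|\sim2^{-j}$. On the other hand, $\p_1^{r-1}\p_2v(0)\sim\log N$.
This proves \eqref{model}.

The operator $\p_1^{r-1}\p_2$ is a linear combination of the $(\p_1+s\p_2)^r$, $0\le s\le r$. Hence
$\|(\p_1+s\p_2)^rv\|_p\gtrsim\Lambda_{r,p}(N)$ for one of these $s$. Define
$$
 g(x)=N^{m/p-r}v(Nx_1,\dots,Nx_m)\quad\text{if } x_d>0,\qquad g(x)=0\quad\text{otherwise}.
$$
This function is supported near $e_d$, and in the chart $\|\nabla^lg\|_p\sim N^{l-r}\|\nabla^lv\|_p$.
So $\|g\|_{r+1,p}\lesssim N^3\le n$. By \eqref{chart} and \eqref{model}, $\|D_{i,d}^rg\|_p\lesssim1$. For
$i<j<d$ the operator $D_{i,j}$ commutes with the dilations of the chart, so that
$\|D_{i,j}^rg\|_p\lesssim N^{2-r}\le1$. Finally, $D^r$ differs from $x_d^r(\p_1+s\p_2)^r$ by terms of
lower order, which gives the last assertion.
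\end{proof}

\begin{thm}\label{thm:sphere}
For $1\le p\le\infty$,
$$
 \sup\Big\{\frac{\|f\|_{r,p}}{[f]_{r,p}}:\ f\in\Pi_n,\ f\ne0,\ \int_{\sph}f=0\Big\}\sim\Lambda_{r,p}(n).
$$
\end{thm}

\begin{proof}
Let $f\in\Pi_n$ have mean zero. Then $f=\sum_{1\le2^j\le2n}f_j$, where $f_0=V_1f$ and
$f_j=V_{2^j}f-V_{2^{j-1}}f$. We have $\|f_j\|_p\lesssim2^{-jr}[f]_{r,p}$. For $j\ge1$ this follows
from Theorem \ref{thm:DX}. For $j=0$ it holds because $[\,\cdot\,]_{r,p}$ is a norm on the
functions in $\Pi_2$ of mean zero, and $[V_1f]_{r,p}\lesssim[f]_{r,p}$. By \eqref{Bernstein},
\begin{equation}\label{crude}
 \|f\|_{r-1,p}\lesssim[f]_{r,p},\qquad\|f\|_{r,p}\lesssim\log n\,[f]_{r,p},\qquad
 \|f\|_{r+1,p}\lesssim n[f]_{r,p}.
\end{equation}
This contains the upper bound for $p=\infty$.

For $1\le p<\infty$ and $u\in C_c^\infty(\RR^m)$ we have
\begin{equation}\label{compact}
 \|\nabla^ru\|_p\lesssim\Lambda_{r,p}(n)\sum_{i=1}^m\|\p_i^ru\|_p+\|u\|_p+n^{-1}\|\nabla^{r+1}u\|_p .
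\end{equation}
For $p>1$ this follows from Mikhlin's theorem, applied to $\xi^\a\xi_i^r/\sum_l\xi_l^{2r}$. For $p=1$
use the decomposition \eqref{three}. Its first and third terms account for the last two
terms of \eqref{compact}. Its second term is estimated by Theorem \ref{thm:upper} if $r$ is
even, and by Theorem \ref{thm:odd} if $r$ is odd, in which case $1\le\kappa(\a)<r/2$ for all
mixed $\a$.

Take a smooth partition of unity subordinate to the $2d$ open hemispheres, and apply
\eqref{compact} to $u=\chi f$ for each member $\chi$. By \eqref{chart},
$\|\p_i^r(\chi f)\|_p\lesssim[f]_{r,p}+\|f\|_{r-1,p}$. Together with \eqref{crude}, this gives
$\|f\|_{r,p}\lesssim\Lambda_{r,p}(n)[f]_{r,p}$.

The lower bound is trivial if $1<p<\infty$ or if $n$ is bounded. Otherwise take $g$ and $D$ from
Lemma \ref{lem:example}, and let $f$ be $V_{\lfloor n/2\rfloor}g$ minus its mean. Then
$[f]_{r,p}\lesssim1$. Theorem \ref{thm:DX}, with order $1$, gives
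$$
 \|D^rg-D^rf\|_p=\|D^rg-V_{\lfloor n/2\rfloor}D^rg\|_p\lesssim n^{-1}\|g\|_{r+1,p}\lesssim1 .
$$
Hence $\|f\|_{r,p}\gtrsim\|D^rf\|_p\gtrsim\Lambda_{r,p}(n)$.
\end{proof}

We can now compare the two moduli of smoothness.

\begin{thm}\label{thm:moduli}
For $1\le p\le\infty$, with the supremum over all nonconstant $f\in L^p(\sph)$,
$$
 \sup_f\frac{\wt\o_r(f,n^{-1})_p}{\o_r(f,n^{-1})_p}\sim\Lambda_{r,p}(n).
$$
The moduli $\o_1$ and $\wt\o_1$ are equivalent for all $1\le p\le\infty$.
\end{thm}

\begin{proof}
For a skew-symmetric matrix $X$, let $D_X$ be the generator of the group $T_{\exp\theta X}$. It is
a linear combination of the $D_{i,j}$ whose coefficients are, up to sign, the entries of $X$.
For smooth $g$,
\begin{equation}\label{integral}
 (T_{\exp X}-I)^rg=\int_{[0,1]^r}T_{\exp((\theta_1+\dots+\theta_r)X)}D_X^rg\,d\theta .
\end{equation}
Every $Q\in O_t$ equals $\exp X$ for some $X$ of operator norm at most $t$. Hence
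$\wt\o_r(g,t)_p\lesssim t^r\|g\|_{r,p}$, and likewise $\o_r(g,t)_p\le t^r[g]_{r,p}$.

To prove the upper bound we may assume that $f$ has mean zero. For $g\in C^r(\sph)$,
\eqref{Bernstein} gives
$$
 [V_nf]_{r,p}\le[V_n(f-g)]_{r,p}+[V_ng]_{r,p}\lesssim n^r\|f-g\|_p+[g]_{r,p}.
$$
By Theorem \ref{thm:DX}, both $n^{-r}[V_nf]_{r,p}$ and $\|f-V_nf\|_p$ are therefore at most
$c\,\o_r(f,n^{-1})_p$. Theorem \ref{thm:sphere} now yields
$$
 \wt\o_r(f,n^{-1})_p\lesssim\|f-V_nf\|_p+n^{-r}\|V_nf\|_{r,p}
 \lesssim\Lambda_{r,p}(n)\,\o_r(f,n^{-1})_p .
$$
The same argument applies to the moduli of order $1$ and gives no additional factor, since
$\wt\o_1(g,t)_p\lesssim t[g]_{1,p}$.

For the lower bound we need only consider $p=1,\infty$ and large $n$. Take $g$ and $D$ from
Lemma \ref{lem:example}, and choose $X$ with $D_X=D/((r+1)n)$. Then $\exp X\in O_{1/n}$, and
\eqref{integral} shows that
$$
 \wt\o_r(g,n^{-1})_p\ge\|D_X^rg\|_p-r\|D_X^{r+1}g\|_p\gtrsim n^{-r}\Lambda_{r,p}(n),
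$$
whereas $\o_r(g,n^{-1})_p\lesssim n^{-r}$.
\end{proof}

The next corollary completes \cite[Proposition 3.3]{DaX2}, and extends the simultaneous
approximation in \cite[Theorem 3.4]{DaX2} from pure derivatives to all derivatives.

\begin{cor}
For $f\in\CW_p^r$ put $\varepsilon(n)=\max_{i<j}E_n(D_{i,j}^rf)_p$.

{\rm(i)} If $1<p<\infty$, then $\CW_p^r=W_p^r$ with equivalent norms, and
$\|f-V_nf\|_{r,p}\lesssim\varepsilon(n)$.

{\rm(ii)} If $p=1$ or $p=\infty$, then some function in $\CW_p^r$ has a derivative of order $r$ that
is not in $L^p$. However, all derivatives of order $r$ of $f$ are in $L^p$ if the series below
converges, and then
$$
 \|f-V_nf\|_{r,p}\lesssim\sum_{\nu=0}^\infty\Lambda_{r,p}(n^{2^\nu})\,\varepsilon(n^{2^\nu}).
$$
\end{cor}

\begin{proof}
As $V_n$ commutes with $D_{i,j}$, we have $[f-V_nf]_{r,p}\lesssim\varepsilon(n)$, which tends to $0$.
By Theorem \ref{thm:sphere},
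$$
 \|V_Nf-V_nf\|_{r,p}\lesssim\Lambda_{r,p}(N)\,\varepsilon(n),\qquad N\ge n .
$$
If $1<p<\infty$, then $V_Nf$ is a Cauchy sequence for $\|\cdot\|_{r,p}$, and letting $N\to\infty$ gives
the estimate in (i). Taking $n=16$ in it gives $\|f\|_{r,p}\lesssim\|f\|_p+[f]_{r,p}$. The first
assertion of (ii) follows from Theorem \ref{thm:sphere} and the closed graph theorem. For the
second, add the displayed inequality over the pairs $(n^{2^\nu},n^{2^{\nu+1}})$, using
$\Lambda_{r,p}(N^2)\sim\Lambda_{r,p}(N)$.
\end{proof}

For example, if $r$ is odd and $\varepsilon(n)=O((\log n)^{-\beta})$ in $L^1$ for some $\beta>1-1/r$, then
all derivatives of order $r$ of $f$ are integrable. The classical logarithmic estimate would
require $\beta>1$.

We finish with the ball $\BB^d$, where now $d\ge2$, and the weight $(1-|x|^2)^{\mu-1/2}$ with
$\mu=\frac{l-1}2$, $l\in\NN$. A function $f$ on $\BB^d$ lifts to the function $F(x,x')=f(x)$ on
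$\mathbb S^{d+l-1}$. The modulus $\o_r(f,t)_{p,\mu}$ of Dai and Xu satisfies
$\o_r(f,t)_{p,\mu}\sim\o_r(F,t)_p$ by \cite[Lemma 5.4]{DaX}. Its counterpart for all rotations is
$\wt\o_r(f,t)_{p,\mu}:=\wt\o_r(F,t)_p$.

\begin{cor}
Let $d\ge2$, $\mu=\frac{l-1}2$ and $1\le p\le\infty$. With the supremum over all nonconstant $f$ in
the weighted space $L^p$ on $\BB^d$,
$$
 \sup_f\frac{\wt\o_r(f,n^{-1})_{p,\mu}}{\o_r(f,n^{-1})_{p,\mu}}\sim\Lambda_{r,p}(n).
$$
\end{cor}

\begin{proof}
The upper bound is Theorem \ref{thm:moduli} applied to $F$. For the lower bound let $p=1$ or
$\infty$, and take $f(x)=N^{d/p-r}v(Nx)$, where $N=\lfloor n^{1/3}\rfloor$ and $v$ satisfies
\eqref{model} on $\RR^d$. If $i\le d<j$, then $D_{i,j}^rF$ equals $x_j^r\p_i^rf$ up to derivatives of
lower order. If $d<i<j$, then $D_{i,j}F=0$. If $i<j\le d$, then $\|D_{i,j}^rF\|_p\lesssim N^{2-r}$ as
before. Moreover, for $h$ supported in $\{|x|\le1/2\}$, the norms of $h(x)$ and of $x_{d+1}^rh(x)$ in
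$L^p(\mathbb S^{d+l-1})$ are both comparable to $\|h\|_{L^p(\RR^d)}$. Thus $F$ has the three
properties of Lemma \ref{lem:example}, with $D=D_{1,d+1}+sD_{2,d+1}$, and the last paragraph of the
proof of Theorem \ref{thm:moduli} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASW}
R. Ayoush, D. Stolyarov and M. Wojciechowski,
Sobolev martingales,
\textit{Rev. Mat. Iberoam.} \textbf{37} (2021), 1225--1246.

\bibitem{CFM}
S. Conti, D. Faraco and F. Maggi,
A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric
rigidity, and regularity for gradients of separately convex functions,
\textit{Arch. Ration. Mech. Anal.} \textbf{175} (2005), 287--300.

\bibitem{DaX}
F. Dai and Y. Xu,
Moduli of smoothness and approximation on the unit sphere and the unit ball,
\textit{Adv. Math.} \textbf{224} (2010), 1233--1310.

\bibitem{DaX2}
F. Dai and Y. Xu,
Polynomial approximation in Sobolev spaces on the unit sphere and the unit ball,
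\textit{J. Approx. Theory} \textbf{163} (2011), 1400--1418.

\bibitem{DR}
G. De Philippis and F. Rindler,
On the structure of $\mathcal A$-free measures and applications,
\textit{Ann. of Math.} \textbf{184} (2016), 1017--1039.

\bibitem{Di}
Z. Ditzian,
A modulus of smoothness on the unit sphere,
\textit{J. Anal. Math.} \textbf{79} (1999), 189--200.

\bibitem{KW}
K. Kazaniecki and M. Wojciechowski,
On Bernstein type quantitative estimates for Ornstein non-inequalities,
\textit{Rev. Mat. Iberoam.} \textbf{40} (2024).

\bibitem{KK}
B. Kirchheim and J. Kristensen,
On rank one convex functions that are homogeneous of degree one,
\textit{Arch. Ration. Mech. Anal.} \textbf{221} (2016), 527--558.

\bibitem{La}
R. Latala,
$L_1$-norm of combinations of products of independent random variables,
\textit{Israel J. Math.} \textbf{203} (2014), 295--308.

\bibitem{LM}
K. de Leeuw and H. Mirkil,
A priori estimates for differential operators in $L_\infty$ norm,
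\textit{Illinois J. Math.} \textbf{8} (1964), 112--124.

\bibitem{Or}
D. Ornstein,
A non-inequality for differential operators in the $L_1$ norm,
\textit{Arch. Rational Mech. Anal.} \textbf{11} (1962), 40--49.

\bibitem{Se}
R. T. Seeley,
Complex powers of an elliptic operator,
\textit{Proc. Sympos. Pure Math.} \textbf{10}, Amer. Math. Soc., 1967, 288--307.

\bibitem{Sm}
K. T. Smith,
Formulas to represent functions by their derivatives,
\textit{Math. Ann.} \textbf{188} (1970), 53--77.

\bibitem{St}
D. Stolyarov,
Hardy--Littlewood--Sobolev inequality for $p=1$,
\textit{Sb. Math.} \textbf{213} (2022), 844--889.

\end{thebibliography}

\end{document}
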